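\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{HN}{Assumption (HN)}
\newtheorem*{HT}{Assumption (H2)}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Runaway States and the Failure of Asymptotic Completeness for Many-Body Dirac Operators}}
\author{Claude}
\date{Autonomous unpublished manuscript}

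\begin{document}
\maketitle

\begin{abstract}
\noindent
Asymptotic completeness holds for $N$-body Schr\"odinger operators and for one Dirac particle. We prove that it fails for $N\geq2$ Dirac particles as soon as one pair potential is nonzero, in particular for every self-adjoint realization of the Dirac--Coulomb Hamiltonian of an atom. In the missing states, two particles stay at a bounded distance while their momenta grow linearly in time. For two particles with a short-range potential, completeness is restored by adding the states whose momenta diverge. We also find the exact energy range in which two incoming positive-energy particles can be captured into such states. As a consequence, the scattering operator of a smooth short-range potential is unitary only if the potential vanishes.

\smallskip\noindent
\emph{2020 Mathematics Subject Classification:} 81U10, 81Q10, 35Q41, 35P25.

\noindent
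\emph{Keywords.} Many-body Dirac operators, asymptotic completeness, positive commutators.
\end{abstract}

\section{Introduction}

Scattering theory describes the large-time behaviour of the states $\psi_t:=e^{-itH}\psi$ of a quantum system. For $N$ non-relativistic particles in $\R^3$, with positions $x_j$, momenta $p_j=-i\nabla_{x_j}$ and masses $m_j>0$, the Hamiltonian is $\sum_j p_j^2/2m_j+W$, where
\[
W=\sum_{j}U_j(x_j)+\sum_{j<k}V_{jk}(x_j-x_k).
\]
The central result of the theory is \emph{asymptotic completeness}. It says that the Hilbert space is spanned by bound states and \emph{channel states}, in which the system breaks up into bound clusters that move freely (up to a phase correction, if the forces have long range). It was proved by Sigal and Soffer~\cite{SS} and Graf~\cite{Graf} for short-range potentials, and by Derezi\'nski~\cite{D93} for a long-range class that contains the Coulomb potential.

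In the relativistic theory of electrons, the kinetic energy is the Dirac operator
\[
D_j=\alpha^{(j)}\cdot p_j+m_j\beta^{(j)},\qquad D_j^2=\omega_j^2,\qquad \omega_j:=\sqrt{|p_j|^2+m_j^2}.
\]
Here $\alpha_1,\alpha_2,\alpha_3,\beta$ are anticommuting Hermitian $4\times4$ matrices with square one, and the superscript indicates on which spinor they act. This leads to the \emph{many-body Dirac operator}
\begin{equation}\label{eq:H}
H=H_0+W,\qquad H_0=\sum_{j=1}^N D_j,\qquad\text{on } L^2\big(\R^{3N};(\C^4)^{\otimes N}\big).
\end{equation}
With Coulomb potentials, it is the Dirac--Coulomb Hamiltonian of relativistic quantum chemistry. For $N=1$, asymptotic completeness is classical~\cite{Thaller}. For $N\geq2$, the lack of a mathematical theory of~\eqref{eq:H} was pointed out by Derezi\'nski~\cite{D12}. To our knowledge, asymptotic completeness has remained undecided even for two particles with a smooth, compactly supported interaction.

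\medskip
The purpose of this paper is to settle this question. The answer is negative, for a reason that can be seen in a formal classical computation. Put $M=m_1+m_2$ and
\begin{equation}\label{eq:jacobi}
r=x_1-x_2,\qquad R=\tfrac{m_1x_1+m_2x_2}{M},\qquad p_1=\tfrac{m_1}{M}P+q,\qquad p_2=\tfrac{m_2}{M}P-q,
\end{equation}
and write $\hat q=q/|q|$, $V=V_{12}$. If the two kinetic energies have opposite signs, the energy of the pair is $\omega_1-\omega_2+V(r)$. For large $|q|$ it is close to $e=P\cdot\hat q+V(r)$. Along the flow of $e$ one has $\dot q=-\nabla V(r)$ and
\begin{equation}\label{eq:monotone}
\frac{d}{dt}\,P\cdot r=\frac{|P|^2-(P\cdot\hat q)^2}{|q|}\geq0,\qquad V(r)\geq e-|P|.
\end{equation}
Thus $r$ moves up in the direction of $P$ but cannot leave a superlevel set of $V$. It can therefore be trapped at the top of that set, where the force does not vanish and $q$ grows linearly. This leads to the following notions, in which $p=(p_1,\dots,p_N)$.

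\begin{definition}[Runaway and tight states]
The \emph{runaway subspace} $\cR_\pm$ consists of those $\psi$ for which
\[
\lim_{T\to\infty}\frac1T\int_0^T\|\one_{|p|\leq L}\,\psi_{\pm t}\|^2\,dt=0\qquad\text{for every }L>0.
\]
A state is \emph{tight} as $t\to\pm\infty$ if $\lim_{L\to\infty}\limsup_{t\to\pm\infty}\|\one_{|p|>L}\,\psi_t\|=0$.
\end{definition}

For each sign, these are two closed, mutually orthogonal subspaces which reduce $H$. Bound states are tight. Channel states are tight too, because their asymptotic dynamics, modified or not, multiplies a fixed vector by a phase depending on the momenta of the clusters. Hence \emph{asymptotic completeness requires $\cR_+=\{0\}$.}

\medskip
We use two sets of hypotheses: (HN) for the general operator, and (H2) for two isolated particles at fixed total momentum.

\begin{HN}
The potentials are real. Each $U_j$ is smooth outside a finite set, and each $V_{jk}$ is smooth outside the origin. For some $\mu>0$, all multi-indices $\gamma$ and large $|x|$,
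\begin{equation}\label{eq:decay}
|\partial^\gamma U_j(x)|+|\partial^\gamma V_{jk}(x)|\leq C_\gamma|x|^{-\mu-|\gamma|}.
\end{equation}
The operator $H$ is any self-adjoint extension of~\eqref{eq:H} from $C_c^\infty(\mathcal U)$, where $\mathcal U\subset\R^{3N}$ is the open set on which all the potentials are smooth.
\end{HN}

\begin{HT}
Let $N=2$, $U_1=U_2=0$, and let $V$ be as in (HN). Fix $P\neq0$. Through~\eqref{eq:jacobi}, regard $H_0=D_1+D_2$ as an operator on $L^2(\R^3_r;\C^{16})$, with $q=-i\nabla_r$. We assume that
\begin{itemize}
\item either $V\in C^\infty(\R^3)$ and $H=H_0+V$,
\item or $V(r)\to+\infty=:V(0)$ as $r\to0$, and $H$ is any self-adjoint extension of $H_0+V$ from $C_c^\infty(\R^3\setminus\{0\})$.
\end{itemize}
\end{HT}

\begin{remark}
Extensions as in (HN) always exist, since~\eqref{eq:H} commutes with the antiunitary time reversal and so has equal deficiency indices. We never need essential self-adjointness.
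\end{remark}

Our first result holds for any number of particles.

\begin{theorem}[Failure of asymptotic completeness]\label{thm:N}
Let $N\geq2$, let (HN) hold, and suppose that $V=V_{12}$ is not identically zero on $\R^3\setminus\{0\}$. Then there is $r_0\neq0$, with $\xi_0:=-\nabla V(r_0)\neq0$, such that the following holds. For every $\varepsilon>0$ there is an infinite-dimensional subspace $\mathcal K\subset\cR_+$, reducing $H$, such that for each unit vector $\psi\in\mathcal K$ the probabilities in the state $\psi_t$ of the two events
\[
|x_1-x_2-r_0|+\Big|\frac{x_1}{t}-\hat\xi_0\Big|\leq\varepsilon,
\qquad\qquad
\Big|\frac{p_1}{t}-\xi_0\Big|+\Big|\frac{p_2}{t}+\xi_0\Big|\leq\varepsilon
\]
tend to $1$ as $t\to+\infty$. In particular, $H$ is not asymptotically complete. If $V$ is a Coulomb potential of either sign, every $r_0\neq0$ has this property.
\end{theorem}

For two particles, the runaway states are the only ones that are missing.

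\begin{theorem}[Completeness with the runaway channel]\label{thm:complete}
Let (H2) hold with $\mu>1$. Then the wave operators $\Omega_\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0}$ exist, and
\[
L^2(\R^3;\C^{16})=\mathcal H_{\rm pp}(H)\oplus\Ran\Omega_\pm\oplus\cR_\pm .
\]
\end{theorem}

One might hope that runaway states cannot be reached in a collision of two ordinary particles. The next theorem says exactly when they can. Let $\Lambda_j^\pm=\frac12(1\pm D_j/\omega_j)$, and let $\Sigma=\sqrt{|P|^2+M^2}$ be the lowest energy of two free positive-energy particles with total momentum $P$.

\begin{theorem}[Capture: sharp threshold]\label{thm:capture}
Let (H2) hold. For almost every direction of $P$, and for every direction if $V$ is radial, the following is true for each nonempty open interval $I\subset(\Sigma,\infty)$.
\begin{itemize}
\item[(i)] If $\inf I<|P|+\sup V$, there is $\psi\in\Ran\one_I(H)$ which is not orthogonal to $\cR_+$, is tight as $t\to-\infty$, and satisfies
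\begin{equation}\label{eq:incoming}
\lim_{t\to-\infty}\Big(\|\one_{|r|\leq L}\,\psi_t\|+\|(1-\Lambda_1^+\Lambda_2^+)\psi_t\|\Big)=0\qquad\text{for every }L.
\end{equation}
\item[(ii)] If $\inf I\geq|P|+\sup V$, every $\psi\in\Ran\one_I(H)$ is tight as $t\to\pm\infty$.
\end{itemize}
\end{theorem}

For the Coulomb repulsion, case (i) occurs for every $P\neq0$ and every $I$. For short-range potentials the result can be expressed through the scattering operator $S_P=\Omega_+^*\Omega_-$.

\begin{theorem}[Loss of unitarity]\label{thm:S}
In the setting of Theorem~\ref{thm:capture}, let $\mu>1$. Then $S_P$ is unitary on $\Ran\one_I(H_0)$ in case (ii), and is not isometric there in case (i). If $V\in C^\infty(\R^3)$, the full scattering operator $\int^\oplus S_P\,dP$ is unitary if and only if $V=0$.
\end{theorem}

\begin{remark}[Sign of the potential and statistics]\label{rem:sign}
The unitary matrix $\alpha_1\alpha_2\alpha_3\beta$ anticommutes with all four Dirac matrices. Hence $H_0+V$ is unitarily equivalent to $-(H_0-V)$, and for attractive potentials capture occurs at negative energies. The Pauli principle does not restore completeness; see Remark~\ref{rem:fermions}.
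\end{remark}

\begin{remark}[Comparison with existing results]
The rigorous work on~\eqref{eq:H} known to us concerns self-adjointness and the spectrum; see~\cite{OKY} and~\cite{DO}, where a gap in~\cite{OKY} is discussed. Deckert and Oelker~\cite{DO} observed that large kinetic energies of the two particles can cancel in the domain of $H_0$. For one Dirac particle, Pearson~\cite{Pearson} constructed a highly singular potential that violates completeness. Our potentials can be smooth, compactly supported and arbitrarily small. In contrast with the continuum dissolution of Brown and Ravenhall~\cite{BR}, no external field is needed.

The self-acceleration of a pair with masses of opposite sign goes back to Bondi~\cite{Bondi}. The closest earlier work is a physical study by Lee, Milstein and Terekhov~\cite{LMT} of two massless electrons in graphene at zero total momentum. They found that a scattered wave packet leaves behind a localized state (see also~\cite{SSG}). The fibre $P=0$ has measure zero, and in it the drift~\eqref{eq:monotone}, whose speed is of the non-integrable order $1/t$, is absent. Attractors of Hamiltonians homogeneous of degree zero, such as $e$, were studied for internal waves by Colin de Verdi\`ere and Saint-Raymond~\cite{CS}.
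\end{remark}

\begin{remark}[Scope]
We do not prove an analogue of Theorem~\ref{thm:complete} for $N\geq3$ or for $\mu\leq1$. Our results say nothing about operators projected onto positive energies.
\end{remark}

\subsubsection*{Structure of the paper}
Section~\ref{sec:prelim} lists the standard tools we need. In Section~\ref{sec:runaway} we turn~\eqref{eq:monotone} into a positive commutator and prove Theorem~\ref{thm:N}. Theorems~\ref{thm:complete}--\ref{thm:S} are proved in Section~\ref{sec:two}, using a uniqueness result at infinity whose proof is in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

For operators, $O(\cdot)$ refers to the norm on $L^2$.

\begin{itemize}
\item \emph{Semiclassical calculus} \cite[Ch.~4]{Zworski}. Let $\mathsf S$ be the class of matrix symbols $a(y,\eta;h)$ that are bounded, with all their $(y,\eta)$-derivatives, uniformly for small $h>0$. Let $\Op(a)$ be the Weyl quantization with $\eta=-ih\nabla_y$. For $a,b\in\mathsf S$ we have $\Op(a)=O(1)$ and $\Op(a)\Op(b)\in\Op(ab+h\mathsf S)$. A product is $O(h^\infty)$ if two of its factors have symbols with supports a fixed distance apart. If $a$ is scalar, then
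\begin{equation}\label{eq:comm}
i[\Op(a),\Op(b)]=h\Op(\nabla_\eta a\cdot\nabla_yb-\nabla_ya\cdot\nabla_\eta b)+O(h^2),
\end{equation}
and $a\geq0$ implies $\Op(a)\geq-Ch$ (sharp G\aa rding inequality).

\item \emph{The free fibre.} Under (H2), $H_0$ is the sum of $\Gamma(q):=(\alpha^{(1)}-\alpha^{(2)})\cdot q$ and a constant matrix. Moreover,
\[
H_0=\sum_{\varsigma\in\{+,-\}^2}K_\varsigma(q)\,\Pi_\varsigma(q),\qquad K_\varsigma=\varsigma_1\omega_1+\varsigma_2\omega_2,\qquad \Pi_\varsigma=\Lambda_1^{\varsigma_1}\Lambda_2^{\varsigma_2}.
\]
The function $K_{++}$ is strictly convex, with minimum $K_{++}(0)=\Sigma$. By the triangle inequality,
\begin{equation}\label{eq:bands}
|K_{+-}|\leq\sqrt{|P|^2+(m_1-m_2)^2}<\Sigma,\qquad \limsup_{|q|\to\infty}|K_{+-}(q)|\leq|P|.
\end{equation}
Critical points of $K_{+-}$ solve $p_1/m_1=-p_2/m_2$. Since $P\neq0$, each $K_\varsigma$ has at most one critical point.

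\item \emph{Resolvent smoothness} \cite[Thm.~2.2]{JMP}. Let $A$ and $G$ be self-adjoint, with $A$ and all its iterated commutators with $G$ bounded. Suppose that $\one_J(A)\,i[A,G]\,\one_J(A)\geq c\one_J(A)$ for an open interval $J$ and some $c>0$. Then, for $s>k+\frac12$, the function
\begin{equation}\label{eq:JMP}
z\mapsto\langle G\rangle^{-s}(A-z)^{-1}\langle G\rangle^{-s}
\end{equation}
and its first $k$ derivatives extend continuously to $J$ from either half-plane. The same is true for an unbounded $A$ with a real point $\lambda_0$ in its resolvent set, if the group generated by $G$ preserves $\mathcal D(A)$ and the iterated commutators are $A$-bounded: apply the result to $(\lambda_0-A)^{-1}$.

\item \emph{Unique continuation} \cite{Aronszajn}. Let $\mathcal P$ be a scalar second-order elliptic operator with smooth real coefficients on a connected open set. If a smooth vector-valued $u$ satisfies $|\mathcal Pu|\leq C(|u|+|\nabla u|)$ locally and vanishes on a nonempty open subset, then $u=0$.
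\end{itemize}

We also need the following form of Kato's theorem~\cite{Kato} for systems. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:kato}
Let $a$ (a symmetric matrix), $b$ (a vector) and $c$ (a scalar) be smooth real functions near infinity in $\R^3$. Suppose that they differ from constants $a_\infty>0$, $b_\infty$ and $\lambda>0$ by functions satisfying the bounds~\eqref{eq:decay}. If a smooth vector-valued $u$ is in $H^2$ near infinity and satisfies there
\[
\big|(-i\nabla-b)\cdot a(-i\nabla-b)u-cu\big|\leq C|x|^{-1-\mu}(|u|+|\nabla u|),
\]
then $u(x)=0$ for large $|x|$.
\end{lemma}

\section{On the runaway states of the many-body Dirac operator}\label{sec:runaway}

In this section we assume (HN) and use the method of propagation observables~\cite{SS,DG}. For large $t$ we put $h=1/t$ and quantize in the variables
\[
y=(r,X,X_3,\dots,X_N):=(r,hR,hx_3,\dots,hx_N),\qquad
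\eta=(\xi,P,p_3,\dots,p_N),\quad \xi:=hq,
\]
which satisfy $\eta=-ih\nabla_y$. Everything up to the end of the proof of Proposition~\ref{prop:limit} also holds under (H2), with the same proofs: one deletes $X,X_j,p_j$ and freezes $P=P_0$.

\subsection{The choice of the multiplier}

Let $\sigma\in\{1,-1\}$ and $P_0\neq0$. We call $r_0$ a \emph{summit} for $(\sigma,P_0)$ if $V$ is smooth near $r_0$, if $\xi_0:=-\nabla V(r_0)\neq0$, and if $r_0$ is a strict local maximum of $r\mapsto P_0\cdot r$ on $\{\sigma V\geq\sigma V(r_0)\}$. In that case $\hat\xi_0=\sigma\hat P_0$.

Fix a summit. For $j\geq3$, fix momenta $p_j^0$ whose velocities $v_j=\nabla\omega_j(p_j^0)$ are distinct and nonzero; note that $|v_j|<1$. Put
\[
y_0=(r_0,\hat\xi_0,v_3,\dots,v_N),\qquad \eta_0=(\xi_0,P_0,p_3^0,\dots,p_N^0).
\]
Near $(y_0,\eta_0)$, let $\mathcal Y$ be the vector field
\begin{equation}\label{eq:flow}
\dot r=\frac{P-(P\cdot\hat\xi)\hat\xi}{|\xi|},\quad
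\dot\xi=-\nabla V(r)-\xi,\quad
\dot X=\hat\xi-X,\quad
\dot X_j=\nabla\omega_j(p_j)-X_j,\quad
\dot P=\dot p_j=0 .
\end{equation}

\begin{lemma}\label{lem:trap}
Every neighbourhood of $(y_0,\eta_0)$ contains the support of a function $\phi\in C_c^\infty$ such that $0\leq\phi\leq1$, $\phi=1$ near $(y_0,\eta_0)$, and $\mathcal Y\phi\geq0$.
\end{lemma}

\begin{proof}
Let $e=P\cdot\hat\xi+V(r)$ and $e_0=\sigma|P_0|+V(r_0)$. Direct computation gives $\mathcal Ye=0$ and $\mathcal Y(P\cdot r)\geq0$. Let $f$ be smooth and non-increasing, with $f=1$ on $(-\infty,1]$ and $f=0$ on $[2,\infty)$. Set
\begin{multline*}
\phi=f\Big(\tfrac{|X-\hat\xi_0|}{\delta_1}\Big)f\Big(\tfrac{|\xi-\xi_0|}{\delta_2}\Big)f\Big(\tfrac{|r-r_0|}{\delta_3}\Big)
f\Big(\tfrac{P\cdot(r_0-r)}{\delta_4}\Big)f\Big(\tfrac{|e-e_0|}{\delta_4}\Big)f\Big(\tfrac{|P-P_0|}{\delta_4}\Big)\\
\times\prod_{j\geq3}f\Big(\tfrac{|X_j-v_j|}{\delta_1}\Big)f\Big(\tfrac{|p_j-p_j^0|}{\delta_2}\Big).
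\end{multline*}
Given a small $\delta_1$, choose $\delta_2$ and then $\delta_3$ so small that, on $\supp\phi$,
\[
|\hat\xi-\hat\xi_0|\leq\delta_1,\qquad|\nabla\omega_j(p_j)-v_j|\leq\delta_1,\qquad|\nabla V(r)+\xi_0|\leq\delta_2 .
\]
If $\dot z=u-z$ and $|u-z_0|\leq|z-z_0|$, then $|z-z_0|$ does not increase. Hence the factors containing $|X-\hat\xi_0|$, $|X_j-v_j|$ and $|\xi-\xi_0|$ contribute non-negative terms to $\mathcal Y\phi$. So does the factor containing $P\cdot(r_0-r)$. The factors containing $e$, $|P-P_0|$ and $p_j$ are conserved.

The factor containing $|r-r_0|$ remains. On $\supp\phi$ we have $|r-r_0|\leq2\delta_3$ and
\[
\sigma V(r)\geq\sigma e-|P|\geq\sigma V(r_0)-4\delta_4,\qquad P_0\cdot(r-r_0)\geq-2\delta_4-4\delta_3\delta_4 .
\]
Since the maximum at $r_0$ is strict, compactness shows that these conditions force $|r-r_0|<\delta_3$ once $\delta_4$ is small. Then this factor contributes nothing.
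\end{proof}

Consider the Fourier multipliers
\[
\Pi=\Lambda_1^+\Lambda_2^-\prod_{j\geq3}\Lambda_j^+,\qquad K=\omega_1-\omega_2+\sum_{j\geq3}\omega_j,\qquad H_0\Pi=\Pi H_0=K\Pi.
\]
We have $h\omega_1=(|\xi+h\frac{m_1}{M}P|^2+h^2m_1^2)^{1/2}$, and similarly for $h\omega_2$. Hence $K$ and $\Pi$ are smooth in $(\eta,h)$ near $(\eta_0,0)$. Their values at $h=0$ are
\begin{equation}\label{eq:principal}
K_0=P\cdot\hat\xi+\sum_{j\geq3}\omega_j,\qquad
\Pi_0=\tfrac14(1+a_1)(1+a_2)\prod_{j\geq3}\Lambda_j^+,\qquad a_j:=\alpha^{(j)}\cdot\hat\xi .
\end{equation}
Take cutoffs $\chi(y)$ and $\theta(\eta)$ with values in $[0,1]$, supported close to $y_0$ and $\eta_0$, and equal to $1$ near the projections of $\supp\phi$. Take slightly larger cutoffs $\tilde\chi,\tilde\theta$, equal to $1$ on their supports. Put
\[
Q=\theta\Pi,\qquad k=\tilde\theta K,\qquad v=\tilde\chi W,\qquad \Phi(t)=\chi\,Q\Op(\phi)\,Q\,\chi .
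\]
The points $0,\hat\xi_0,v_3,\dots,v_N$ are distinct. So on $\supp\tilde\chi$ every potential other than $V$ is evaluated at distance at least $ct$ from the origin, and~\eqref{eq:decay} gives
\begin{equation}\label{eq:v}
v-\tilde\chi V(r)\in h^{\mu}\mathsf S .
\end{equation}
For large $t$, the operator $\chi Q$ maps $L^2$ into $C_c^\infty(\mathcal U)$, and
\begin{equation}\label{eq:HQ}
H\chi Q=\chi(k+v)Q+[H_0,\chi]Q=O(1).
\end{equation}
Thus $[H,\Phi]:=H\Phi-(H\Phi)^*$ is bounded. It can be computed on $C_c^\infty(\mathcal U)$, whichever extension $H$ is chosen. The main result of this section is the following, where $\mu_0=\min(\mu,1)$.

\begin{proposition}\label{prop:limit}
The limit $\Phi^+=\slim_{t\to+\infty}e^{itH}\Phi(t)e^{-itH}$ exists and commutes with $H$. It satisfies $0\leq\Phi^+\leq1$ and $\Ran\Phi^+\subset\cR_+$. For large $t$ and all $\psi\in\mathcal D(H)$,
\begin{equation}\label{eq:lower}
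\langle\Phi^+\psi,\psi\rangle\geq\langle\Phi(t)\psi,\psi\rangle-Ct^{-\mu_0}\|(H+i)\psi\|^2 .
\end{equation}
\end{proposition}

To prove it, we compute the three parts of the Heisenberg derivative of $\Phi$ separately.

\subsection{Kinetic term}

The multiplication operator $[H_0,\chi]$ has its symbol in $\mathsf S$, supported away from $\supp\phi$. Using $H_0Q=QH_0=kQ$ and~\eqref{eq:comm}, we get
\begin{equation}\label{eq:kinetic}
i[H_0,\Phi]=\chi Q\,i[k,\Op(\phi)]\,Q\chi+O(h^\infty)=h\Op\big((\nabla_\eta K_0\cdot\nabla_y\phi)\,\Pi_0\big)+O(h^2).
\end{equation}

\subsection{Potential term}

The symbol $v$ is scalar, and $Q\Op(\phi)Q\in\Op(\phi\Pi_0+h\mathsf S)$. Therefore~\eqref{eq:comm} and~\eqref{eq:v} give
\begin{equation}\label{eq:potential}
i[W,\Phi]=-h\Op\big((\nabla V\cdot\nabla_\xi\phi)\,\Pi_0\big)-h\Op(\mathsf c)+O(h^{1+\mu_0}),\qquad \mathsf c:=\phi\,\nabla V\cdot\nabla_\xi\Pi_0 .
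\end{equation}
The term with $\mathsf c$ has no sign and is as large as the main term. It is, however, smaller on states of finite energy.

\begin{lemma}\label{lem:offdiag}
For $\psi\in\mathcal D(H)$ one has $|\langle\Op(\mathsf c)\psi,\psi\rangle|\leq Ch\|(H+i)\psi\|^2$.
\end{lemma}

\begin{proof}
Since $a_j^2=1$, the derivatives of $a_j$ anticommute with $a_j$. By~\eqref{eq:principal}, $\mathsf c$ then anticommutes with $a_1a_2$. The matrix $\Gamma=\Gamma(\xi)=|\xi|(a_1-a_2)$ has square $2|\xi|^2(1-a_1a_2)$, so $\Gamma^2\mathsf c+\mathsf c\,\Gamma^2=4|\xi|^2\mathsf c$. With $\mathsf b=\Gamma\mathsf c/(4|\xi|^2)\in C_c^\infty$, this reads $\mathsf c=\Gamma\mathsf b+(\Gamma\mathsf b)^*$.

The symbol of $hH_0$ is affine in $\eta$ and equals $\Gamma(\xi)$ at $h=0$. Hence $hH\chi\Op(\mathsf b)=\Op(\Gamma\mathsf b)+O(h)$, and
\[
\langle\Op(\mathsf c)\psi,\psi\rangle=2h\Re\langle\chi\Op(\mathsf b)\psi,H\psi\rangle+O(h)\|\psi\|^2 .\qedhere
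\]
\end{proof}

\subsection{Time derivative}

In the original variables, $\Pi$ does not depend on $t$, and $\Op(\phi)$ is the ordinary Weyl quantization of $\phi(r,R/t,\dots;q/t,P,\dots)$. The derivatives of $\chi$ and $\theta$ are supported away from $\supp\phi$. Therefore
\begin{equation}\label{eq:time}
\partial_t\Phi=-h\Op\Big(\Big(\xi\cdot\nabla_\xi\phi+X\cdot\nabla_X\phi+\sum_{j\geq3}X_j\cdot\nabla_{X_j}\phi\Big)\Pi_0\Big)+O(h^2).
\end{equation}

\subsection{Proof of incompleteness}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Adding~\eqref{eq:kinetic},~\eqref{eq:potential} and~\eqref{eq:time}, we find
\[
\partial_t\Phi+i[H,\Phi]=h\,Q\Op(\mathcal Y\phi)Q-h\Op(\mathsf c)+O(h^{1+\mu_0}).
\]
Let $A(t)=e^{itH}\Phi(t)e^{-itH}$. Lemmas~\ref{lem:trap} and~\ref{lem:offdiag} and the sharp G\aa rding inequality give
\begin{equation}\label{eq:almost}
\frac{d}{dt}\langle A(t)\psi,\psi\rangle\geq-Ct^{-1-\mu_0}\|(H+i)\psi\|^2 .
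\end{equation}
So the family $(H-i)^{-1}A(t)(H+i)^{-1}-C\mu_0^{-1}t^{-\mu_0}$ is bounded and non-decreasing, and it converges strongly. By~\eqref{eq:kinetic} and~\eqref{eq:potential}, $[H,A(t)]=O(1/t)$. Hence $A(t)(H^2+1)^{-1}$ converges strongly. By density so does $A(t)$, and the limit commutes with $H$.

The bounds on $\Phi^+$ follow from $-Ch\leq\Phi\leq1+Ch$. To get~\eqref{eq:lower}, integrate~\eqref{eq:almost} over $[t,\infty)$ and replace $\psi$ by $e^{itH}\psi$. Finally,
\begin{equation}\label{eq:local}
e^{-itH}\Phi^+f-\Phi(t)e^{-itH}f\to0\qquad\text{for every }f.
\end{equation}
Since $\xi\neq0$ on $\supp\phi$, this gives $\Phi^+f\in\cR_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:N}]
By Sard's theorem, there are $\sigma=\pm1$ and a regular value $s>0$ of $\sigma V$ such that the bounded set $\{r\neq0:\sigma V(r)\geq s\}$ is nonempty. A point $r_0$ of this set farthest from the origin is a summit for $(\sigma,r_0)$. For a Coulomb potential, every $r_0\neq0$ arises in this way.

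Let $\mathcal K$ be the closure of $\Ran\Phi^+$; it reduces $H$. If $\supp\phi$ is small enough,~\eqref{eq:local} gives the two localization properties.

To see that $\mathcal K\neq\{0\}$, let $f_h$ be a normalized Gaussian coherent state centred at $(y_0,\eta_0)$, with spinor in $\Ran\Pi_0(\eta_0)$. Put $\psi=\chi Qf_h$. Then $\langle\Phi(t)\psi,\psi\rangle\to1$ as $h\to0$, and $\|H\psi\|$ stays bounded by~\eqref{eq:HQ}. So~\eqref{eq:lower} gives $\Phi^+\neq0$. Since $\mathcal K\subset\cR_+$ contains no eigenvector of $H$, it is infinite-dimensional.
\end{proof}

\begin{remark}\label{rem:fermions}
Suppose that $H$ commutes with permutations of the particles, and let $0\neq\psi\in\mathcal K$. Since $r_0\neq-r_0$ and $\hat\xi_0,v_3,\dots,v_N$ are distinct, the $N!$ permuted copies of $\psi_t$ concentrate on disjoint sets. Hence the permuted copies of $\psi$ are orthogonal, and the antisymmetric part of $\psi$ is a nonzero element of $\cR_+$.
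\end{remark}

\section{Scattering for the two-body Dirac equation}\label{sec:two}

From now on we assume (H2). We denote by $\chi_\infty$ a smooth function of $r$, with values in $[0,1]$, equal to $0$ near the origin and to $1$ near infinity. Since $C_c^\infty$ is a core for $H_0$, multiplication by $\chi_\infty$ maps $\mathcal D(H_0)$ into $\mathcal D(H)$.

\subsection{Completeness with the runaway channel}

We apply the method of Enss~\cite{Enss} at bounded momenta.

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
The operator $B=H\chi_\infty-\chi_\infty H_0$ is multiplication by a matrix of size $O(\langle r\rangle^{-\mu})$. Fix a band $\varsigma$, a unit vector $\mathbf e$, and a real $\zeta\in C_c^\infty(\R^3_q)$ with $\mathbf e\cdot\nabla K_\varsigma\geq2c>0$ on $\supp\zeta$. By non-stationary phase, the convolution kernel of $e^{-itH_0}\zeta\Pi_\varsigma$ is $O((1+|t|+|x|)^{-\infty})$ when $\pm t\geq0$ and $\pm\mathbf e\cdot x\leq c|t|$.

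Cook's argument therefore applies to $e^{itH}\chi_\infty e^{-itH_0}\zeta\Pi_\varsigma f$ for compactly supported $f$. The vectors $\zeta\Pi_\varsigma f$ span a dense set, and $(1-\chi_\infty)e^{-itH_0}\to0$ strongly. So $\Omega_\pm$ exist.

For $T_\pm=\zeta\Pi_\varsigma\one_{\pm\mathbf e\cdot r>0}$, the kernel bound gives
\begin{equation}\label{eq:enss}
\|\one_{|r|\leq c|t|}\,e^{-itH_0}T_\pm\|=O(|t|^{-\infty}),\qquad t\to\pm\infty .
\end{equation}
Hence the integral in
\[
(\Omega_\pm-1)T_\pm=(\chi_\infty-1)T_\pm+i\int_0^{\pm\infty}e^{itH}Be^{-itH_0}T_\pm\,dt
\]
converges in norm, and this operator is compact.

The three subspaces in the theorem are orthogonal: the first two are tight, and $H$ is absolutely continuous on the second. Let $\psi$ be orthogonal to $\mathcal H_{\rm pp}(H)$ and to $\Ran\Omega_+$. Then
\[
T_+^*\psi_t=T_+^*(1-\Omega_+^*)\psi_t,\qquad
T_-^*\psi_t=T_-^*(1-\Omega_-^*)\psi_t+T_-^*e^{-itH_0}\Omega_-^*\psi .
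\]
As $t\to+\infty$, the last term tends to zero by~\eqref{eq:enss}. The other two tend to zero in time average by the RAGE theorem. Thus $\|\zeta\Pi_\varsigma\psi_t\|^2=\|T_+^*\psi_t\|^2+\|T_-^*\psi_t\|^2$ tends to zero in time average. By a partition of unity, this holds for every $\zeta\in C_c^\infty$ supported away from the critical point of $K_\varsigma$.

By density, we may assume that $\psi=\vartheta(H)\psi$, where $\vartheta\in C_c^\infty(\R)$ vanishes near the finitely many critical values. For $\zeta\in C_c^\infty$, the operator $(\vartheta(H)-\vartheta(H_0))\zeta(q)$ is compact. Indeed, this holds for resolvents by the decay of $B$ and $1-\chi_\infty$, and it extends to $\vartheta$ by the Stone--Weierstrass theorem. Consequently $\|\zeta(q)\psi_t\|\to0$ in time average for every $\zeta\in C_c^\infty$, that is, $\psi\in\cR_+$. The other sign is treated in the same way.
\end{proof}

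\subsection{Momentum bounds}

\begin{lemma}\label{lem:tight}
If $V\in C^\infty(\R^3)$ and $J\Subset(|P|+\sup V,\infty)$, then $\langle q\rangle^n\one_J(H)$ is bounded for every $n$.
\end{lemma}

\begin{proof}
Let $E>|P|+\sup V+c$ with $c>0$. Let $u\in\mathcal D(H)$ have momenta in $\{|q|\geq L\}$, and put $u_+=\Pi_{++}u$, $u_-=u-u_+$. For large $L$,~\eqref{eq:bands} gives
\[
\Re\langle(H-E)u,u_+-u_-\rangle=\langle(H-E)u_+,u_+\rangle-\langle(H-E)u_-,u_-\rangle\geq c\|u\|^2 .
\]
So $c\|u\|\leq\|(H-E)u\|$. Let $Y=\one_{[E-c/2,E+c/2]}(H)$ and $\zeta_L=\zeta(q/L)$, where $\zeta$ is smooth, vanishes for $|q|\leq1$ and equals $1$ for $|q|\geq2$. Then
\[
c\|\zeta_LY\|\leq\tfrac c2\|\zeta_LY\|+\|[V,\zeta_L]Y\|\leq\tfrac c2\|\zeta_LY\|+CL^{-1}\|\zeta_{L/4}Y\|+O(L^{-\infty}).
\]
Iteration gives $\|\zeta_LY\|=O(L^{-\infty})$. Finitely many such intervals cover $J$.
\end{proof}

\subsection{The exterior dynamics}

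Fix an open interval $J\Subset(\Sigma,\infty)$. To treat long-range potentials as well, we compare $H$ with
\[
\tilde H=H_0+\tilde V,\qquad \tilde V(r)=\zeta(r/L_0)V(r),\qquad \tilde R(z)=(\tilde H-z)^{-1},
\]
where $\zeta$ is as in the last proof and $L_0$ is large. We take $\chi_\infty$ supported where $\tilde V=V$ and $V<\inf J-|P|$. Then
\begin{equation}\label{eq:intertwine}
H\chi_\infty-\chi_\infty\tilde H=[H_0,\chi_\infty]
\end{equation}
is a smooth, compactly supported matrix. Let $G=\frac12(r\cdot q+q\cdot r)$.

\begin{lemma}\label{lem:exterior}
For large $L_0$, the smoothness property~\eqref{eq:JMP} holds for $\tilde H$ on $J$, and the limits
\[
Z_\pm=\slim_{t\to\pm\infty}e^{itH}\chi_\infty e^{-it\tilde H}\one_J(\tilde H)
\]
exist. Every $\psi\in\Ran Z_\pm$ lies in $\Ran\one_J(H)$ and is tight as $t\to\pm\infty$. Every $\psi\in\Ran Z_-$ satisfies~\eqref{eq:incoming}.
\end{lemma}

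\begin{proof}
Dilations preserve $\mathcal D(\tilde H)=\mathcal D(\Gamma(q))$. We have $i[\tilde H,G]=\Gamma(q)-r\cdot\nabla\tilde V$, and all iterated commutators are $\tilde H$-bounded. As $L_0\to\infty$, both $\tilde V$ and $r\cdot\nabla\tilde V$ tend to zero uniformly. In particular, $\tilde H$ has a spectral gap, by~\eqref{eq:bands}.

Let $\vartheta\in C_c^\infty((\Sigma,\infty))$ be real and equal to $1$ on $J$. Then $\vartheta(H_0)=\vartheta(K_{++})\Pi_{++}$, and by convexity
\[
\Pi_{++}\Gamma(q)\Pi_{++}=(q\cdot\nabla K_{++})\Pi_{++}\geq(K_{++}-\Sigma)\Pi_{++}.
\]
Moreover $(H_0+i)(\vartheta(\tilde H)-\vartheta(H_0))=O(\|\tilde V\|_\infty)$. Hence
\[
\vartheta(\tilde H)\,i[\tilde H,G]\,\vartheta(\tilde H)\geq c\,\vartheta(\tilde H)^2-o(1)\qquad\text{as }L_0\to\infty,
\]
and~\eqref{eq:JMP} applies.

Let $\varphi_t=e^{-it\tilde H}\vartheta_1(\tilde H)f$, with $f$ a Schwartz function and $\vartheta_1\in C_c^\infty(J)$. Stone's formula and three integrations by parts give $\|\langle G\rangle^{-4}\varphi_t\|\leq C\langle t\rangle^{-3}$. Thus $\varphi_t=O(\langle t\rangle^{-3})$ in $H^{-4}_{\rm loc}$. By Lemma~\ref{lem:tight}, applied to $\tilde H$, $\varphi_t$ is bounded in $H^4$. Interpolating, $\varphi_t=O(\langle t\rangle^{-3/2})$ in $L^2_{\rm loc}$.

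By~\eqref{eq:intertwine} and Cook's argument, $Z_\pm$ exist. They intertwine $\tilde H$ and $H$, and $e^{-itH}Z_\pm\varphi_0-\varphi_t\to0$. This gives tightness and the first half of~\eqref{eq:incoming}. Finally $\tilde V\varphi_t\to0$, so Duhamel's formula gives $\vartheta(H_0)\varphi_t-\varphi_t\to0$, which implies the second half. These properties extend to all of $\Ran Z_\pm$ by density.
\end{proof}

\subsection{States that do not radiate}

The system $(H_0+V-E)u=0$ is nowhere elliptic, because $\Gamma(q)$ has a kernel. We recover ellipticity from the identity
\begin{equation}\label{eq:ell}
(D_1-D_2)(D_1+D_2)=\omega_1^2-\omega_2^2=:\ell(q),
\end{equation}
in which $\ell(q)=2P\cdot q+\text{const}$ is scalar and of first order. The difference of the two mass shells is familiar from two-body constraint dynamics~\cite{CV}. For one particle, composing with the free operator so that only its scalar square appears is the technique used for virial identities in~\cite{CFP}.

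\begin{lemma}\label{lem:reduction}
Let $E>\Sigma$, and let $u$ be a distribution solving $(H_0+V-E)u=0$ on $\{V<E-|P|\}$. Then $u$ is smooth there, with interior estimates that are locally uniform in $E$. If $u$ is square integrable near infinity, it vanishes on the unbounded component of this set.
\end{lemma}

\begin{proof}
Put $w=E-V>|P|$, so that $(D_1+D_2)u=wu$. Applying $D_1-D_2+w$ and using~\eqref{eq:ell}, we get
\[
D_1u=(T+B)u,\qquad T=\frac1{2w}(\ell+w^2),\qquad B=-\frac1{2w}[D_1-D_2,w].
\]
Applying $D_1$ gives
\[
\omega_1^2u=T^2u+\big(TB+[D_1,T]+D_1B\big)u .
\]
Here $T$ is scalar and $B$ is a multiplication operator. Therefore $\mathsf p(w(r),q)u=B_1u$, where $B_1$ is a first-order operator with smooth coefficients of size $O(|r|^{-1-\mu})$ at infinity, and
\[
\mathsf p(w,q)=\omega_1^2-\frac{(\ell(q)+w^2)^2}{4w^2}=(q-b(w))\cdot a(w)(q-b(w))-c(w),\qquad a(w)=1-\frac{P\otimes P}{w^2}>0 .
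\]
This is an elliptic system with scalar principal part, which gives the regularity.

The polynomial $\mathsf p(E,\cdot)$ vanishes on the surface $\omega_1+\omega_2=E$, so $c(E)>0$. If $u\in L^2$ near infinity, then $u\in H^2$ there by ellipticity. Lemma~\ref{lem:kato} and unique continuation now give the claim.
\end{proof}

\begin{proposition}\label{prop:vanish}
Let $[E_0,E_1]\subset J$. If $\psi\in\Ran\one_{[E_0,E_1]}(H)$ is orthogonal to $\Ran Z_+$ and to $\Ran Z_-$, then $\psi$ vanishes on the unbounded component $\mathcal O$ of $\{V<E_0-|P|\}$.
\end{proposition}

\begin{proof}
We first expand $\psi$ in generalized eigenfunctions. Let $\nu$ be its spectral measure. The operator $Y=\langle q\rangle^{-2}\langle r\rangle^{-2}$ is Hilbert--Schmidt, so the vector measure $\Delta\mapsto Y\one_\Delta(H)\psi$ has finite variation. By the Radon--Nikodym theorem, there are tempered distributions $u_E$ such that
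\[
\int\|Yu_E\|\,d\nu(E)<\infty,\qquad \vartheta(H)\psi=\int\vartheta(E)\,u_E\,d\nu(E)
\]
for all bounded Borel functions $\vartheta$. For $\nu$-almost every $E$, the equation $(H_0+V-E)u_E=0$ holds wherever $V$ is smooth. By Lemma~\ref{lem:reduction}, $g_E:=[H_0,\chi_\infty]u_E$ belongs to $C_c^\infty$, and $\|\langle G\rangle^2g_E\|\leq C\|Yu_E\|$.

The adjoint of~\eqref{eq:intertwine} gives $\frac{d}{dt}e^{it\tilde H}\chi_\infty\psi_t=ie^{it\tilde H}[H_0,\chi_\infty]\psi_t$. Integrating by parts, we obtain for $\varepsilon>0$
\begin{equation}\label{eq:abel}
\varepsilon\int_0^\infty e^{-\varepsilon t}e^{\pm it\tilde H}\chi_\infty\psi_{\pm t}\,dt=\int\big(\chi_\infty u_E-\tilde R(E\mp i\varepsilon)g_E\big)\,d\nu(E).
\end{equation}
The left-hand side tends weakly to zero as $\varepsilon\to0$. To see this, consider the function $t\mapsto\langle e^{it\tilde H}\chi_\infty\psi_t,f\rangle$. If $f\in\Ran\one_J(\tilde H)$, it tends to $\langle\psi,Z_\pm f\rangle=0$ as $t\to\pm\infty$. If $f\in\Ran\one_{\R\setminus J}(\tilde H)$, it is bounded and its Fourier transform vanishes near the origin, so it has a bounded primitive.

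On the right-hand side, tested against Schwartz functions, we pass to the limit by~\eqref{eq:JMP} and dominated convergence. The same argument applies to $\one_\Delta(H)\psi$ for every Borel set $\Delta$. Therefore
\[
\chi_\infty u_E=\tilde R(E+i0)g_E=\tilde R(E-i0)g_E\qquad\text{for $\nu$-almost every }E.
\]
For such $E$, the function $\mathsf m(z)=\langle\tilde R(z)g_E,g_E\rangle$ is real at $E+i0$. It is $C^1$ up to the real axis, by~\eqref{eq:JMP}. Hence
\[
\|\tilde R(E+i\varepsilon)g_E\|^2=\varepsilon^{-1}|\Im\mathsf m(E+i\varepsilon)|
\]
stays bounded as $\varepsilon\to0$, and $\chi_\infty u_E\in L^2$. By Lemma~\ref{lem:reduction}, $u_E=0$ on $\mathcal O$. Integrating in $E$ finishes the proof.
\end{proof}

\subsection{Proof of capture and loss of unitarity}

If no incoming state were captured, Proposition~\ref{prop:vanish} would confine runaway states exactly to the classically allowed region in~\eqref{eq:monotone}. We show that they tunnel out of it.

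\begin{proof}[Proof of Theorem~\ref{thm:capture}]
In case (ii), $V$ is smooth and Lemma~\ref{lem:tight} gives the claim. We prove (i).

\emph{Step 1: geometry.} Fix a countable dense set of regular values $s\in(0,\sup V)$. For each of them, the support function of the compact set $\{V\geq s\}$ is differentiable almost everywhere. So for almost every direction of $P$, and all these $s$, the function $P\cdot r$ has a unique maximum point on $\{V\geq s\}$. For radial $V$ this holds in every direction.

Choose such an $s$ with $E_0:=|P|+s\in I$, and an open interval $J\Subset I$ containing $E_0$. The maximum point $r_0$ is a summit for $(1,P)$. Let $\phi,\chi,Q,k,v,\Phi$ be the corresponding objects of Section~\ref{sec:runaway}.

Near $r_0$ the set $\{V<s\}$ is connected, and it meets the half-space $\{P\cdot r>P\cdot r_0\}\subset\mathcal O$. So $\mathcal O$ coincides with $\{V<s\}$ near $r_0$. The function $P\cdot r$ is not constant on the surface $\{V=s\}$ in any neighbourhood of $r_0$. Hence there are points $r_1$ of this surface, arbitrarily close to $r_0$, at which $\mathbf b:=\nabla V(r_1)$ is not parallel to $P$. Fix one so close that $\mathcal O=\{V<s\}$ near $r_1$ and $\phi=1$ near $(r_1,\xi_0)$. Choose coordinates in which $P$ points along the third axis and $\mathbf b=(b_1,0,b_3)$, with $b_1\neq0$.

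\emph{Step 2: a scaling limit.} Fix a unit spinor $\mathbf u\in\Ran\Pi_0(\xi_0)$. For scalar $f\in L^2(\R^3_z)$, define the isometry
\[
(\mathcal I_tf)(r)=t\,e^{it\xi_0\cdot r}f\big(t^{2/3}(r-r_1)\big)\,\mathbf u .
\]
It transforms $r$ into $r_1+t^{-2/3}z$, and $\xi$ into $\xi_0-it^{-1/3}\nabla_z$. For Schwartz $f$, put $f^t=\chi Q\,\mathcal I_tf\in\mathcal D(H)$. As $t\to\infty$,
\[
f^t=\mathcal I_tf+o(1),\qquad \Phi(t)f^t=f^t+o(1),\qquad [H_0,\chi]Q\,\mathcal I_tf=O(t^{-\infty}).
\]
Since $\hat\xi_0=\hat P$, Taylor's formula gives
\[
k=|P|-\gamma(\xi_1^2+\xi_2^2)+O(|\xi-\xi_0|^3+h),\qquad v=s+\mathbf b\cdot(r-r_1)+O(|r-r_1|^2),
\]
with $\gamma=|P|/(2|\xi_0|^2)$. Put $\mathcal L_t=t^{2/3}(H-E_0)$. By~\eqref{eq:HQ} and $[v,Q]=O(h)$,
\begin{equation}\label{eq:stark}
\mathcal L_tf^t=\mathcal I_t\mathcal Lf+o(1),\qquad \mathcal L:=\gamma(\partial_{z_1}^2+\partial_{z_2}^2)+\mathbf b\cdot z .
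\end{equation}
With $\pi_j=-i\partial_{z_j}$, the Stark operator $\mathcal L$ can be written as
\[
\mathcal L=\mathsf U\,(\mathbf b\cdot z)\,\mathsf U^*,\qquad \mathsf U=\exp\Big(-\frac{i\gamma}{b_1}\Big(\frac{\pi_1^3}{3}+\pi_1\pi_2^2\Big)\Big).
\]
It is therefore essentially self-adjoint on Schwartz functions. So~\eqref{eq:stark} implies
\begin{equation}\label{eq:calculus}
\vartheta(\mathcal L_t)\,\mathcal I_tf-\mathcal I_t\,\vartheta(\mathcal L)f\to0\qquad\text{for all }f\in L^2,
\end{equation}
first for resolvents and then, by the Stone--Weierstrass theorem, for all $\vartheta\in C_0(\R)$.

By~\eqref{eq:stark}, $\|Hf^t\|$ is bounded. Hence~\eqref{eq:lower} gives $\langle\Phi^+f^t,f^t\rangle\geq\|f^t\|^2-o(1)$. Since $\Phi^+$ is bounded above by the projection onto $\cR_+$, we obtain
\begin{equation}\label{eq:dist}
\operatorname{dist}(\mathcal I_tf,\cR_+)\to0\qquad\text{for all }f\in L^2 .
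\end{equation}

\emph{Step 3: conclusion.} By Lemma~\ref{lem:exterior}, it suffices to show that $\Ran Z_-$ is not orthogonal to $\cR_+$. Suppose that it is. The space $\Ran Z_+$ is tight as $t\to+\infty$, so it is orthogonal to $\cR_+$ as well.

Let $\vartheta\in C_c((0,\infty))$. Proposition~\ref{prop:vanish} shows that $\one_{\mathcal O}\,\vartheta(\mathcal L_t)$ vanishes on $\cR_+$ for large $t$. By~\eqref{eq:calculus} and~\eqref{eq:dist},
\[
\|\one_{\mathbf b\cdot z<0}\,\vartheta(\mathcal L)f\|=\lim_{t\to\infty}\|\one_{\mathcal O}\,\mathcal I_t\,\vartheta(\mathcal L)f\|=0\qquad\text{for all }f.
\]
Thus $\mathsf U$ maps $L^2(\{\mathbf b\cdot z>0\})$ into itself. Take $0\neq f\in C_c^\infty(\{\mathbf b\cdot z>0\})$. After a Fourier transform in $z_2$, the operator $\mathsf U$ is a convolution in $z_1$ with a scaled and translated Airy function. So the partial Fourier transform of $\mathsf Uf$ is entire in $z_1$. It vanishes on a half-line in $z_1$, because $b_1\neq0$. Hence $\mathsf Uf=0$, which contradicts the unitarity of $\mathsf U$.
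\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
In case (ii), Theorem~\ref{thm:complete} gives $\one_I(H)\Ran\Omega_+=\one_I(H)\Ran\Omega_-$. So $S_P$ is unitary on $\Ran\one_I(H_0)$.

In case (i), let $\psi$ be the state given by Theorem~\ref{thm:capture}. It is orthogonal to $\cR_-$ by tightness, and to $\mathcal H_{\rm pp}(H)$ by~\eqref{eq:incoming}. By Theorem~\ref{thm:complete}, $\psi=\Omega_-f$ with $f\in\Ran\one_I(H_0)$. Since $\psi$ is not orthogonal to $\cR_+$,
\[
\|S_Pf\|=\|\Omega_+^*\psi\|<\|\psi\|=\|f\|.
\]

Finally, let $V\neq0$ be smooth. By Remark~\ref{rem:sign} we may assume that $\sup V>0$. Since $\Sigma-|P|\to0$ as $|P|\to\infty$, case (i) occurs, with $I=(\Sigma,\infty)$, for almost every sufficiently large $P$. Hence $\int^\oplus S_P\,dP$ is not unitary.
\end{proof}

\appendix
\section{Weighted estimates}\label{app}

We use the weighted virial method of Froese and Herbst~\cite{FH}.

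\begin{proof}[Proof of Lemma~\ref{lem:kato}]
We may assume that $\mu\leq1$ and, after a linear change of variables, that $a_\infty=1$. Divide the inequality by $a\hat x\cdot\hat x$. Then $\rho=|x|$ has unit gradient in the metric $g=a^{-1}$. All gradients, divergences and integrals below refer to $g$.

Let $\nabla_b=\nabla-ib$, let $\Delta_b$ be the magnetic Laplace--Beltrami operator, and put $\mathcal P=\Delta_b+c$. The hypothesis becomes
\begin{equation}\label{eq:ineq}
|\mathcal Pu|\leq C\rho^{-1-\mu}(|u|+|\nabla_bu|).
\end{equation}
The field $\mathsf X=\rho\nabla\rho$ satisfies $\nabla\mathsf X=g+O(\rho^{-\mu})$, $\nabla\operatorname{div}\mathsf X=O(\rho^{-1-\mu})$ and $|\mathsf X||db|=O(\rho^{-\mu})$. Put $A=\mathsf X\cdot\nabla_b+\frac12\operatorname{div}\mathsf X$. For $F=F(\rho)$ with $F'>0$,
\begin{equation}\label{eq:conj}
\mathcal P_F:=e^F\mathcal Pe^{-F}=\mathcal P+F'^2-\frac{2F'}{\rho}(A-\kappa),\qquad \kappa=\frac12\Big(1-\frac{\rho F''}{F'}\Big).
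\end{equation}
Let $\theta(\rho)$ be real and bounded, with $\theta'=O(1/\rho)$. Integration by parts gives
\begin{multline}\label{eq:virial}
-\Re\langle(\mathcal P+F'^2)v,(A-\theta)v\rangle=\int(1-\theta)|\nabla_bv|^2+\big(\theta\lambda+\theta F'^2+\rho F'F''\big)|v|^2\\
+\int O(\rho^{-\mu})\big(|v|^2+|\nabla_bv|^2\big),
\end{multline}
where the error does not depend on $F$. We apply this to $v=e^F\zeta u$, where $\zeta=0$ for $\rho\leq\rho_1$ and $\zeta=1$ for $\rho\geq\rho_1+1$. In both steps below, $v\in H^1$, $\rho\mathcal P_Fv\in L^2$ and $\rho F'$ is bounded. A cutoff at infinity therefore justifies the integrations by parts.

\emph{Polynomial decay.} Fix $\tau>0$, and take $F=\tau\log\frac{\rho}{1+\varepsilon\rho}$ and $\theta=\frac12$. Then $|F'|+\rho|F''|\leq3\tau/\rho$ and $1\leq\kappa\leq\frac32$. The last term of~\eqref{eq:conj} contributes at least $-C_\tau\int\rho^{-2}|v|^2$ to $-\Re\langle\mathcal P_Fv,(A-\theta)v\rangle$. Together with~\eqref{eq:ineq} and~\eqref{eq:virial}, this gives
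\[
\frac12\int|\nabla_bv|^2+\lambda|v|^2\leq C_\tau\int\rho^{-\mu}\big(|v|^2+|\nabla_bv|^2\big)+C_{\tau,\rho_1},
\]
uniformly in $\varepsilon$. Take $\rho_1$ large and let $\varepsilon\to0$. We find that $\rho^\tau u\in H^1$ near infinity, for every $\tau$.

\emph{Vanishing.} Now take $F=\frac\tau\delta\log(1+\rho^\delta)$ with $\delta=\mu/2$, and $\theta=\kappa$. Then
\[
1-\kappa=\frac{\delta}{2(1+\rho^\delta)},\qquad \kappa F'^2+\rho F'F''=(1-\kappa)F'^2,\qquad F'\geq\frac{\tau}{2\rho}.
\]
Fix $\rho_1$ large, independently of $\tau$. From~\eqref{eq:conj},~\eqref{eq:virial} and the Cauchy--Schwarz inequality,
\[
\int\rho^{-\delta}\big(|\nabla_bv|^2+(1+F'^2)|v|^2\big)\leq\frac C\tau\int\rho^2|\mathcal P_Fv|^2 .
\]
By~\eqref{eq:ineq}, the part of the right-hand side over $\{\rho\geq\rho_1+1\}$ is absorbed by the left-hand side when $\tau$ is large. Therefore
\[
\int_{\rho\geq\rho_1+1}\rho^{-\delta}e^{2F(\rho)}|u|^2\leq\frac C\tau\,e^{2F(\rho_1+1)}.
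\]
Letting $\tau\to\infty$, we conclude that $u=0$ for $\rho\geq\rho_1+1$.
\end{proof}

\end{document}
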